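\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\FF}{\mathbb{F}}\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cO}{\mathcal{O}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\sig}{sig}\DeclareMathOperator{\Tr}{Tr}

\title{Nonnegative Multivariate Polynomials:\\ rational SOS certificates in singly exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact certificates for integer polynomials in $n$ variables that are nonnegative on $\RR^n$. Such a certificate writes the polynomial as a quotient of two weighted sums of squares (SOS) with rational coefficients.

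We prove that every nonnegative polynomial of degree $d$ and bitsize $\tau$ has a certificate of total bitsize $\tau(2^nd)^{O(n^4)}$. We give a deterministic algorithm that finds a certificate in $\tau^{O(1)}(2^nd)^{O(n^4)}$ bit operations. Thus Hilbert's 17th problem over $\QQ$ is solvable in polynomial time for every fixed number of variables. We make no assumption of strict positivity, compactness or genericity.

We also obtain a Positivstellensatz over $\QQ$ whose bitsize and running time are singly exponential in $n$ and polynomial in the number of constraints.
\end{abstract}

\section{Introduction}

Let $A\in\ZZ[x]$, $x=(x_1,\dots,x_n)$, be nonzero and nonnegative on $\RR^n$. For $n\ge2$ it need not be a sum of squares of polynomials. Artin's solution of Hilbert's 17th problem \cite{Artin} shows that it satisfies an identity
\begin{equation}\label{eq:cert}
A\cdot\sum\nolimits_j w_j\,s_j^2=\sum\nolimits_j w'_j\,s_j'^{\,2},
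\end{equation}
where both sums are nonempty, the weights are positive rationals, and $s_j,s_j'\in\ZZ[x]$ are nonzero. Bender, di Dio and Tsigaridas \cite{BDT} assess a certificate of positivity by five questions.
\begin{enumerate}
\item[$(\mathsf Q_0)$] Which theorem guarantees that it exists?
\item[$(\mathsf Q_1)$] How many bit operations does it take to find it?
\item[$(\mathsf Q_2)$] How many bits does it occupy?
\item[$(\mathsf Q_3)$] How expensive is it to check?
\item[$(\mathsf Q_4)$] When it does not exist, can we exhibit a point where $A<0$?
\end{enumerate}
Refining an algorithm of Chevillard, Harrison, Jolde\c{s} and Lauter \cite{CHJL}, they answer these questions for $n=1$ with small polynomial bounds. For general $n$, Artin answers $(\mathsf Q_0)$, and the critical point method answers $(\mathsf Q_4)$ in singly exponential time \cite{BPR96}. The other three questions are the subject of this paper.

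The closest general result is due to Lombardi, Perrucci and Roy \cite{LPR}. They construct \eqref{eq:cert}, and certificates for the Positivstellensatz, over any ordered field. Their degree bound is a tower of five exponentials, and it is the best published bound for arbitrary $n$ that we know of. The lower bounds on the degree in \cite{BGP,GV} are linear in $n$ for \eqref{eq:cert} and exponential for the Positivstellensatz. Sharper upper bounds exist over $\RR$ for curves and surfaces; see \cite{BSSV} and the references there.

A degree bound over $\RR$ does not by itself answer $(\mathsf Q_1)$ or $(\mathsf Q_2)$. It produces a semidefinite program, which may have no interior point. Scheiderer \cite{Sch} found rational polynomials that are sums of squares over $\RR$ but not over $\QQ$. When rational solutions do exist, the general bound on their bitsize is exponential in the size of the program \cite{SZ}, and such growth does occur for SOS proofs \cite{OD}. For these reasons, efficient exact algorithms have required an interior point \cite{PP,MS}, a radical zero-dimensional gradient ideal \cite{MSV}, or a finite set of points \cite{BKM}. The polynomial-time algorithm of \cite{GMV} solves the approximate membership problem for the SOS cone.

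\paragraph{Our contribution.} We answer $(\mathsf Q_1)$, $(\mathsf Q_2)$ and $(\mathsf Q_3)$ for all nonnegative polynomials.

\begin{maintheorem}[Hilbert's 17th problem over $\QQ$]
Let $A\in\ZZ[x_1,\dots,x_n]$ be nonzero and nonnegative on $\RR^n$, of degree at most $d$ and bitsize at most $\tau$. There is an identity \eqref{eq:cert} of degree $(2^nd)^{O(n^3)}$ and total bitsize $\tau(2^nd)^{O(n^4)}$. A deterministic algorithm computes an identity \eqref{eq:cert} with the same degree bound in $\tau^{O(1)}(2^nd)^{O(n^4)}$ bit operations. The identity can be checked within the same time bound.
\end{maintheorem}

The same holds for the Positivstellensatz of Krivine and Stengle \cite{Kri,Ste}.

\begin{maintheorem}[Positivstellensatz over $\QQ$]
Let $g_1,\dots,g_s,u\in\ZZ[x_1,\dots,x_n]$ have degree at most $d$ and bitsize at most $\tau$. If no real point satisfies $g_1\ge0,\dots,g_s\ge0$ and $u\ne0$, then there is an identity
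\begin{equation}\label{eq:psatz}
u^{2e}+\sum\nolimits_j w_j\,s_j^2\prod\nolimits_{i\in I_j}g_i=0,\qquad w_j\in\QQ_{>0},\quad s_j\in\ZZ[x],
\end{equation}
of degree $(sd)^{O(n^4)}$ and total bitsize $\tau(sd)^{O(n^5)}$. An identity \eqref{eq:psatz} with the same degree bound can be computed deterministically in $\tau^{O(1)}(sd)^{O(n^5)}$ bit operations.
\end{maintheorem}

\noindent\emph{The method.} Artin's proof uses an ordering of $\QQ(x)$ in which $A<0$. We first show that a singly exponential number $m$ of instances of the rule $\sgn(uv)=\sgn u\,\sgn v$ already rules out such an ordering. Like \cite{LPR}, we use Hermite forms, Sylvester's law of inertia and Thom's lemma. We combine them with $\eps$-nets \cite{HW} and the Euler--Jacobi theorem \cite{CDS}.

The result is a case distinction with $2^{O(m)}$ cases, each closed by a linear relation. Merging cases in the usual way doubles the degree at every level. We merge them all at once, at polynomial cost. The tools are the relations of the Witt ring \cite{Lam} and an adaptation of Forster's lower bound for the sign rank \cite{For}.

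The certificate arises as a solution of a very large sparse linear system with more unknowns than equations. Siegel's lemma gives an integer solution whose size does not depend on the number of equations. This is the source of both the rationality and the bitsize bound. Once a short certificate is known to exist, the ellipsoid method and lattice reduction find a certificate.

\paragraph{Organization.} Section~\ref{sec:alg} presents the algorithm and derives both theorems from two propositions. These are proved in Sections~\ref{sec:merge} and~\ref{sec:rules}. The Appendix contains three auxiliary lemmas.

\paragraph{Notation.} All constants in $O(\cdot)$ are absolute and effective, and $\lg=\log_2$. We assume $d\ge2$. For a family $(g_i)$ we put $g_I=\prod_{i\in I}g_i$. The \emph{height} of a polynomial $p$ is $\lg\max|p|$, where the maximum is over complex points whose coordinates have modulus $1$. Height is subadditive on products, and $2^{\text{height}}$ bounds the Euclidean norm of the coefficients. Height and bitsize differ by $O(n+\deg p)$, which does not affect our bounds. A polynomial has \emph{type} $(e,b)$ if its degree is at most $e$ and its height is at most $b$. Vectors are \emph{positively dependent} if a nontrivial nonnegative combination of them vanishes.

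\section{The algorithm}\label{sec:alg}

\begin{definition}
A \emph{refutation} of $H_1,\dots,H_t\in\ZZ[x]$ is an identity $\sum_j w_jH_{I_j}s_j^2=0$ with at least one term, with $w_j\in\QQ_{>0}$ and $0\ne s_j\in\ZZ[x]$. It has type $(e,b)$ if all the $s_j$ do.
\end{definition}

We call $H_1,\dots,H_t$ \emph{infeasible} if they are not all positive at any real point. A refutation of the single polynomial $-A$ is an identity \eqref{eq:cert}.

\subsection{A presentation of the algorithm}

\noindent\textbf{Input:} An infeasible family $h_1,\dots,h_s\in\ZZ[x]$ of type $(d,\tau)$.

\noindent\textbf{Output:} A refutation of $h_1,\dots,h_s$.

\smallskip
If some $h_i$ is zero, then $h_i\cdot1^2=0$ is a refutation, so we exclude this case.

\subsubsection*{[Step 1] Reduce the number of inequalities}
Compute the sign vectors in $\{\pm1\}^s$ that $(h_1,\dots,h_s)$ takes on $\RR^n$. Choose products $H_j=h_{I_j}$, $j\le t$, one after the other. Each must be negative on at least half of the sign vectors on which no earlier product is negative. Stop when no sign vector remains. Grigoriev \cite{Gri} uses products in a similar way.

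\subsubsection*{[Step 2] Set up the Gram system}
Let $K=(2^nsd)^{O(n^3)}$, and let $\mathbf m$ be the vector of monomials of degree at most $K$. Form the linear system
\begin{equation}\label{eq:gram}
\sum\nolimits_{I\subseteq\{1,\dots,t\}}H_I\cdot\mathbf m^{\top}\Gamma_I\,\mathbf m=0,
\end{equation}
whose unknown is the block diagonal symmetric matrix $\Gamma=(\Gamma_I)$.

\subsubsection*{[Step 3] Solve it exactly}
Find a nonzero rational solution $\Gamma\succeq0$. Diagonalize its blocks over $\QQ$, and write each $H_I$ as some $h_J$ times a square.

\subsection{The bit complexity of the steps}

\subsubsection*{[Step 1]}
There are $(sd)^{O(n)}$ sign vectors, and we can list them in $\tau^{O(1)}(sd)^{O(n)}$ bit operations \cite{BPR96}. Each of them has a negative entry, so a uniformly random product is negative on it with probability $1/2$. The method of conditional expectations finds the $I_j$, and $t=O(n\lg(sd))$. The $H_j$ are infeasible, because a nonempty open set contains a point where no $h_i$ vanishes. They have type $(sd,s\tau)$.

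\subsubsection*{[Step 2]}
We show that \eqref{eq:gram} has a short integer solution. This rests on two propositions.

\begin{proposition}[Few sign rules suffice]\label{prop:rules}
Let $H_1,\dots,H_t\in\ZZ[x]$ be nonzero, infeasible and of type $(w,\tau)$, with $w,\tau\ge1$. Put $\Delta=2^t(2^ntw)^n$. There is a list of $\Delta^{O(n)}$ pairs $(u_i,v_i)$ of nonzero integer polynomials of type $(\Delta^{O(1)},\tau\Delta^{O(n)})$ such that no linear map $\lambda:\RR[x]\to\RR$ satisfies
\[
\lambda(1)>0,\qquad \lambda(H_j)>0\ \text{ for all } j,\qquad \lambda(u_i)\lambda(v_i)\lambda(u_iv_i)>0\ \text{ for all } i .
\]
\end{proposition}

\begin{proposition}[Merging the cases]\label{prop:merge}
Let $H_1,\dots,H_t$ and $g_1,\dots,g_m$ be nonzero integer polynomials. Assume that all $H_j$ and all products $g_I$ have type $(E,B)$, with $E,B\ge1$, and put $N=\binom{E+n}{n}$. Assume that for every $\chi\in\{\pm1\}^m$ the polynomials $H_j$ and $\chi_Ig_I$, $I\subseteq\{1,\dots,m\}$, are positively dependent. Then $H_1,\dots,H_t$ have a refutation of type $(N^{O(1)},BN^{O(1)})$.
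\end{proposition}

Let $g_1,\dots,g_m$ be the list of all the $u_i$ and $v_i$. Suppose that the hypothesis of Proposition~\ref{prop:merge} failed for some $\chi$. By Gordan's theorem some $\lambda$ would be positive on all $H_j$ and all $\chi_Ig_I$. This contradicts Proposition~\ref{prop:rules}.

Here $\Delta=(2^nsd)^{O(n)}$, $E=\Delta^{O(n)}$, $B=\tau\Delta^{O(n)}$ and $N=\Delta^{O(n^2)}$. So the $H_j$ have a refutation of type $(K,\tau K)$. By Lemma~\ref{lem:prune} we may assume that it has $K^{O(n)}$ terms, with integer weights of bitsize $\tau K^{O(n)}$. Its Gram matrices form a nonzero integer solution $\Gamma\succeq0$ of \eqref{eq:gram}, of norm at most $R=2^{\tau K^{O(n)}}$.

\subsubsection*{[Step 3]}
The next lemma uses the dimension reduction technique of Gr\"otschel, Lov\'asz and Schrijver \cite{GLS}; see also \cite{Jiang}.

\begin{lemma}\label{lem:solve}
Suppose that a homogeneous linear system over $\ZZ$, in the entries of a symmetric matrix $\Gamma$, has a nonzero integer solution $\Gamma^*\succeq0$ of Euclidean norm at most $R$. Then we can compute a nonzero rational solution $\Gamma\succeq0$ in time polynomial in the size of the system and in $\lg R$.
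\end{lemma}
\begin{proof}
We maintain a lattice of integer solutions that contains $\Gamma^*$, starting with all of them. A round proceeds as follows.

Compute an LLL-reduced basis \cite{LLL}. While its last Gram--Schmidt vector is longer than $R$, delete the last basis vector. This keeps $\Gamma^*$ in the lattice. The remaining $k$ vectors have norm at most $2^kR$, so bitsizes do not accumulate between rounds. Use them as coordinates.

Consider the convex set $\{\Gamma\succeq0,\ \operatorname{tr}\Gamma\ge1,\ \|\Gamma\|\le2R\}$ in their span. Gaussian elimination provides an exact separation oracle for it. In polynomial time, the ellipsoid method \cite[Thm.~3.2.1]{GLS} returns either a point of the set, and then we stop, or an enclosing ellipsoid $\{z:(z-z_0)^\top P^{-1}(z-z_0)\le1\}$ with $\det P<2^{-k(k+2)}$.

In the second case, LLL finds $0\ne c\in\ZZ^k$ with $c^\top Pc\le2^k(\det P)^{1/k}<1/4$. Then $c$ takes at most one integer value on the ellipsoid. The ellipsoid contains both $\Gamma^*$ and $2\Gamma^*$, so $c$ vanishes on $\Gamma^*$. We intersect the lattice with the kernel of $c$, which lowers its rank. The rank cannot reach zero, so some round stops.
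\end{proof}

\subsection{Overall complexity estimates}

The system \eqref{eq:gram} has $2^tK^{O(n)}=K^{O(n)}$ unknowns. We have therefore proved the following.

\begin{theorem}\label{thm:strict}
Let $h_1,\dots,h_s\in\ZZ[x]$ be infeasible and of type $(d,\tau)$. They have a refutation of type $(K,\tau K)$ and total bitsize $\tau K^{O(n)}$, where $K=(2^nsd)^{O(n^3)}$. The algorithm computes a refutation of degree $O(K)$ in $\tau^{O(1)}K^{O(n)}$ bit operations.
\end{theorem}

The case $s=1$, $h_1=-A$ is the first theorem of the introduction. To verify the certificate we expand both sides of \eqref{eq:cert}, which takes polynomial time in its dense size.

\subsection{Positivity over a semialgebraic set}

A refutation of $h_1,\dots,h_s$ has no distinguished term. We now produce the term $u^{2e}$ of \eqref{eq:psatz}.

\begin{proof}[Proof of the second theorem]
We may assume $u\ne0$. Put $\omega=1+\sum x_i^2$. A \emph{term} is a polynomial $w\,g_I\,p^2$ with $w\in\QQ_{>0}$ and $p\in\ZZ[x]$. A product of terms is a term.

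\emph{Passing to strict inequalities.} For $r\ge1$ let
\[
\varphi(r)=\min\{\max\nolimits_i(-g_i(x)):\ \|x\|^2\le r,\ r\,u(x)^2\ge1\}\in(0,\infty].
\]
This function is nonincreasing. By quantifier elimination \cite[Thm.~14.16]{BPR06}, the set $\{(r,y):y\ge\varphi(r)\}$ is described by nonzero integer polynomials of degree at most $a=(sd)^{O(n)}$ and height $\tau(sd)^{O(n)}$. If $\varphi(r)$ is finite, one of them vanishes at $(r,\varphi(r))$. Write it as $y^j(p_0(r)+yp_1(r)+\cdots)$ with $p_0\ne0$. Then $|p_0(r)|\ge1$ for $r\ge2^{\tau(sd)^{O(n)}}$. Together with monotonicity, this gives $\varphi(r)\ge1/(c_0r^a)$ for all $r\ge1$, with $\lg c_0=\tau(sd)^{O(n)}$.

At a point with $u(x)\ne0$, take $r=4^\tau\omega^{d+1}/u^2$. With $c=2c_0\,4^{a\tau}$, one of the polynomials
\[
h_i=c\,\omega^{a(d+1)}g_i+2u^{2a}
\]
is nonpositive there. Such points are dense, so the $h_i$ are infeasible. Let $d_1=(sd)^{O(n)}$ bound both $ad$ and the degrees of the $h_i$. Theorem~\ref{thm:strict} gives a refutation $\sum_jw_jh_{I_j}s_j^2=0$ with $\deg s_j\le D=(sd)^{O(n^4)}$.

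\emph{A small translation.} Put $\psi=u^{2a}/(\gamma\omega^{d_1})$, for a positive integer $\gamma$, and put $k=d_1^2$. For $z\in\{0,\dots,D\}^n$, Taylor's formula gives
\[
h_i(x+\psi z)=h_i(x)+u^{2a}P/(\gamma\omega^k),\qquad\deg P\le2k.
\]
The sum of the absolute values of the coefficients of $P$ is at most $2^{\tau(sd)^{O(n)}}$, independently of $\gamma$. Choose $\gamma$ at least this large.

The polynomial $\omega^k$ is a combination, with positive integer coefficients, of the squares of all monomials of degree at most $k$. So $\omega^k\pm\mu\mu'$ is a weighted SOS for any two such monomials $\mu,\mu'$. Hence so is $\omega^k+P/\gamma$. It follows that $\omega^kh_i(x+\psi z)$ is $u^{2a}$ plus a sum of terms.

Substitute $x+\psi z$ into the refutation, multiply by $\omega^{ks}(\gamma\omega^{d_1})^{2D}$, and sum over $z$. With $\tilde s_z=(\gamma\omega^{d_1})^Ds_1(x+\psi z)$, we find that $w_1u^{2a|I_1|}\sum_z\tilde s_z^{\,2}$ plus a sum of terms is zero.

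Let $x^\alpha$ be a monomial of top degree in $s_1$. The finite difference of order $\alpha$ in $z$ is an integer combination of the $\tilde s_z$. It equals a nonzero constant times $u^{2a|\alpha|}\omega^{d_1(D-|\alpha|)}$. By Lagrange's identity, $\sum_z\tilde s_z^{\,2}$ is therefore a positive multiple of $u^{4a|\alpha|}$ plus a weighted SOS. This gives \eqref{eq:psatz}.

\emph{Size and time.} All terms have degree $O(Dd_1+sk)$. If we start from the short refutation, the squared polynomials have height $\tau(sd)^{O(n^4)}$. We expand the products $h_{I_j}$ one factor at a time. After each multiplication, and once more at the end, we prune the sum of terms by Lemma~\ref{lem:prune}(b). Thus there are never more than $(sd)^{O(n^5)}$ terms, and the stated bounds follow.
\end{proof}

An equation counts as two inequalities. A strict inequality $g>0$ is expressed by $g\ge0$ and a factor $g$ in $u$. To certify that $A\ge0$ on $\{g_i\ge0\}$, add the constraint $-A\ge0$ and take $u=A$.

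\begin{remark}
Exponential dependence on $n$ is necessary in \eqref{eq:psatz}, as in \cite{GV}. Take the equations $x_{i+1}=x_i^d$ for $i<n$ and $x_n=0$, with $u=x_1$. Substituting $x_i=T^{d^{i-1}}$ and comparing orders at $T=0$ shows that $2e\ge d^{n-1}$.
\end{remark}

\section{Merging the cases}\label{sec:merge}

\subsection{Approximate signatures from Siegel's lemma}

If there is no short refutation, then some function behaves almost like the sign at a feasible point.

\begin{lemma}\label{lem:siegel}
Let $H_1,\dots,H_t\in\ZZ[x]$ be nonzero and of type $(E,B)$, with $E,B\ge1$, and let $0<\kappa\le1$. Either they have a refutation of type $\bigl(O(nE/\kappa),O((B+nE)/\kappa)\bigr)$, or there is a map $\sigma$ from the integer polynomials of type $(E,B)$ to $[-1,1]$ such that:
\begin{enumerate}
\item[(S1)] $\sigma(1)=1$ and $\sigma(-g)=-\sigma(g)$;
\item[(S2)] $|\sigma(fg)-\sigma(g)|\le\kappa$ if $f$ is a nonzero square, a positive integer, or one of the $H_j$;
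\item[(S3)] $\bigl|\sigma(ab)+\sigma(a'b)-\sigma((a+a')b)-\sigma(aa'(a+a')b)\bigr|\le\kappa$.
\end{enumerate}
These hold whenever $f,a,a'$ and the arguments of $\sigma$ have type $(E,B)$.
\end{lemma}
\begin{proof}
Instances in which an argument is zero follow from (S1), so we ignore them. Let $\mathcal R=\ZZ[x][y_1,\dots,y_t]/(y_j^2-H_j)$, which is free over $\ZZ[x]$ with basis $(y_I)$. Each instance of (S2) or (S3) comes from an identity
\begin{equation}\label{eq:iso}
\sum\nolimits_{i\le r}g_i\,(Mv)_i^2=\sum\nolimits_{i\le r}g_i'\,v_i^2\qquad(v\in\mathcal R^r,\ r\le4).
\end{equation}
For $f=p^2$ or $f=H_j$, take $M=p$ or $M=y_j$. For a positive integer $f$, take the $4\times4$ matrix of an integer quaternion of norm $f$. For (S3), use
\begin{equation}\label{eq:witt}
a(v_1+a'v_2)^2+a'(v_1-av_2)^2=(a+a')v_1^2+aa'(a+a')v_2^2 .
\end{equation}
So it suffices to find $\sigma$ satisfying (S1) and $\sum\sigma(g_i)-\sum\sigma(g_i')\le\kappa$ for each of these finitely many identities. The reverse inequalities follow by negating all the $g_i$ and $g_i'$.

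Suppose that there is no such $\sigma$. By the minimax theorem there is a list of $W$ identities, with repetitions, whose left-hand sides $\sum\sigma(g_i)-\sum\sigma(g_i')$ add up to more than $\kappa W$ for every $\sigma$ with values in $[-1,1]$ that satisfies (S1). Let $\Phi$ be the diagonal quadratic form with all the entries $g_i$ and $-g_i'$ of this list. Its dimension is $2R$, where $R\le4W$.

Group as many entries as possible into pairs $(g,-g)$. Among the remaining entries, let $c$ be equal to $1$, and let $c'$ be the number of the others. Minimizing over $\sigma$ gives $c-c'>\kappa W\ge\kappa R/4$.

We now parametrize two families of vectors in $\mathcal R^{2R}$.
\begin{itemize}
\item The vectors with blocks $(Mv,v)$ have $R$ parameters. By \eqref{eq:iso}, $\Phi$ vanishes on them.
\item Put $((g+1)z,(g-1)z)$ on each pair, a free parameter $z$ on each of the $c$ entries, and $0$ on the $c'$ entries. This family has $R+(c-c')/2$ parameters. On it, $\Phi$ is a sum of squares $(2gz)^2$ and $z^2$.
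\end{itemize}
Equating the two vectors gives $2R$ linear equations over $\mathcal R$ in at least $2R(1+\kappa/16)$ unknowns.

Let the components of the unknowns have degree at most $K=\lceil64nE/\kappa\rceil$. Since $\binom{K+E+n}{n}\le(1+E/K)^n\binom{K+n}{n}$, we get $\mathcal M$ equations over $\ZZ$ in at least $(1+\kappa/32)\mathcal M$ unknowns. Each equation over $\mathcal R$ involves at most five unknowns. So each integer equation has $\ell^1$-norm at most $L=2^{O(B+E+n)}$, whatever the value of $W$.

As the unknowns range over $\{0,\dots,X\}$, each equation takes at most $L(X+1)$ values. For $X=\lceil L^{32/\kappa}\rceil$, the pigeonhole principle gives a nonzero solution with entries bounded by $X$.

Some $z$ in this solution is nonzero, because otherwise every $v$ would be zero too. Thus a sum of squares of elements of $\mathcal R$, not all zero, vanishes. The coefficient of $y_\emptyset$ in $(\sum_Ip_Iy_I)^2$ is $\sum_IH_Ip_I^2$. Taking this coefficient gives the refutation.
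\end{proof}

\subsection{Proof of Proposition~\ref{prop:merge}}

Note that $N>\max(n,E)$. In this proof, \emph{small} means of type $(N^{O(1)},BN^{O(1)})$. The symbols $\approx$ and $\lesssim$ hide an additive error $N^{O(1)}\kappa$. None of the implied constants depends on $\kappa$. We apply Lemma~\ref{lem:siegel} with parameters that cover all small polynomials, and with $\kappa=N^{-C}$. It suffices to show that $\sigma$ cannot exist when $C$ is large.

Put $\nu=(1+\sigma)/2\in[0,1]$. From (S3) with $b=1$ we get $\nu(a+a')\lesssim\nu(a)+\nu(a')$. Write $P\succeq P'$ if $P-P'$ is a combination of $N^{O(1)}$ squares of small polynomials, with positive rational weights of bitsize $BN^{O(1)}$. If $0\ne P\succeq0$, then clearing denominators and using subadditivity gives $\nu(-P)\approx0$, that is, $\nu(P)\approx1$. Hence, for $N^{O(1)}$ small polynomials $p_i\ne0$ and $P_i$,
\begin{equation}\label{eq:cover}
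0\ne\sum\nolimits_ip_i^2P_i\succeq0\quad\Longrightarrow\quad\sum\nolimits_i\nu(P_i)\gtrsim1 .
\end{equation}

\paragraph{All Fourier coefficients are negligible.} For small $b$, put $F_b(I)=\sigma(bg_I)$. This is a function on the group of subsets of $\{1,\dots,m\}$ under symmetric difference $\triangle$. We claim that, for $I$ uniform,
\begin{equation}\label{eq:fourier}
\widehat F_b(\chi):=\EE_I\,\chi_IF_b(I)\approx0\qquad\text{for every }\chi.
\end{equation}
By hypothesis and Lemma~\ref{lem:prune}(a), there is a relation $a_0+\dots+a_q=0$ with $q\le N$ and no vanishing proper subsum. Each $a_j$ is small, and is a positive integer multiple of some $H_i$ or some $\chi_Jg_J$. Put $\Phi(z)=\EE_I\,\chi_I\sigma(bg_Iz)$. Since $g_Ig_J=g_{I\triangle J}\,g_{I\cap J}^2$, (S2) gives $\Phi(a_jz)\approx\Phi(z)$. The function $\Phi$ is odd and inherits (S3). So Lemma~\ref{lem:cancel} gives $\Phi(1)\approx0$, which is \eqref{eq:fourier}.

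\paragraph{A random test polynomial.} Take $r,\mu,Q,e_a,v_I$ from Lemma~\ref{lem:forster}. For $Y\in\ZZ^{r\times r}$ put $[Y]=\sum Y_{ab}e_ae_b$, and put $\Omega=\sum(e_ae_b)^2$. Draw $I,J$ independently from $\mu$, and let $U=v_I\otimes v_J$ and $u=[U]$. Then $u$ is a positive integer multiple of $g_Ig_J$. Viewing $U$ as a vector of length $r^2$, we have
\[
\|U\|\le Q^2,\qquad\EE\,UU^\top\succeq\delta Q^4\,\mathrm{Id},\qquad\delta=(256r)^{-2}.
\]

Let $\alpha=C_0N$ for a large integer constant $C_0$, and let $S=\alpha r^2Q^2$. Let $\rho$ be the probability distribution on the integer points of the box $[-\alpha S,\alpha S]^{r\times r}$ with $\rho(Y)$ proportional to $\exp(-\|Y\|^2/S^2)$. Draw $Y,Y'$ independently from $\rho$, and put $y=[Y-Y']$. By (S3) with $a=u+y$, $a'=u-y$ and $b=u$,
\begin{equation}\label{eq:psi}
\EE\,\sigma(u(y+u))-\EE\,\sigma(u(y-u))\approx2\,\EE\,\nu(u^2-y^2).
\end{equation}
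We show that the left-hand side is negligible and that the right-hand side is not.

\paragraph{The left-hand side.} Fix $Y'$ and substitute $Z=Y\pm U$. When $Y$ and $Z$ both lie in the box, $\rho(Y)=\rho(Z)\,k_Z(I,J)$, where
\[
k_Z(I,J)=\exp\bigl((\pm2\langle Z,U\rangle-\|U\|^2)/S^2\bigr).
\]
The exponent is a sum of products $\beta(I)\beta'(J)$ with $\sum\|\beta\|_\infty\|\beta'\|_\infty\le3$. Expanding the exponential writes $k_Z$ in the same form, with the bound $e^3$.

If exactly one of $Y,Z$ lies in the box, then it is within distance $S$ of the boundary. This zone has $\rho$-measure $O(r^2e^{-(\alpha-1)^2})$. Up to an error of that order,
\[
\EE_{I,J,Y}\,\sigma(u(y\pm u))\approx\sum\nolimits_Z\rho(Z)\;\EE_{I,J}\,k_Z(I,J)\,F_{[Z-Y']}(I\triangle J).
\]
The density of $\mu$ with respect to the uniform distribution is at most $N$. By Parseval's identity,
\[
\bigl|\EE_{I,J}\,\beta(I)\beta'(J)F_b(I\triangle J)\bigr|\le N^2\|\beta\|_\infty\|\beta'\|_\infty\max\nolimits_\chi|\widehat F_b(\chi)|.
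\]
With \eqref{eq:fourier} and \eqref{eq:psi}, this yields
\begin{equation}\label{eq:upper}
\bar f:=\EE\,\nu(u^2-y^2)\lesssim O\bigl(N^2e^{-(\alpha-1)^2}\bigr).
\end{equation}

\paragraph{The right-hand side.} Call $U$ \emph{light} if $\EE_y\,\nu(u^2-y^2)\le2\bar f/\delta$. By Markov's inequality, the other $U$ have probability at most $\delta/2$. So the light $U$ contribute at least $\theta\,\mathrm{Id}$ to $\EE\,UU^\top$, where $\theta=\delta Q^4/2$. By Carath\'eodory's theorem there are light $U_1,\dots,U_\ell$, with $\ell=r^4+1$, such that $\sum U_kU_k^\top\succeq\theta\,\mathrm{Id}$. Diagonalizing over $\QQ$ gives $\sum u_k^2\succeq\theta\Omega$.

Put $\Theta=r^2\alpha^2S^2$ and $q=1+\lceil8\ell\Theta/\theta\rceil$. Then $q=O(\ell r^6\alpha^4/\delta)$. Draw $Y_1,\dots,Y_q$ independently from $\rho$, and put $y_i=[Y_i]$ and $d_{ij}=y_i-y_j$. We claim that for every outcome
\begin{equation}\label{eq:pigeon}
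\sum\nolimits_{k}\sum\nolimits_{i<j}\nu(u_k^2-d_{ij}^2)\gtrsim1 .
\end{equation}
This is clear if some $d_{ij}$ is zero. Otherwise, let $V=\prod_{i<j}d_{ij}$ and $z_i=\sum_{j\ne i}V/d_{ij}$. We use the classical identities
\[
\sum\nolimits_iz_i^2=2\sum\nolimits_{i<j}(V/d_{ij})^2,\qquad\sum\nolimits_iy_iz_i=\tbinom q2V .
\]
Lagrange's identity gives $q\Theta\,\Omega\succeq\sum y_i^2$ and $(\sum y_i^2)(\sum z_i^2)\succeq\binom q2^2V^2$. Therefore
\[
\sum_k\sum_{i<j}\Bigl(\frac V{d_{ij}}\Bigr)^2(u_k^2-d_{ij}^2)\succeq\Bigl(\frac{\theta(q-1)}{4\Theta}-\ell\Bigr)\binom q2V^2\succeq\ell\binom q2V^2 .
\]
Now \eqref{eq:cover} proves \eqref{eq:pigeon}.

Each $d_{ij}$ has the same distribution as $y$. Taking expectations in \eqref{eq:pigeon} gives $\ell q^2\bar f/\delta\gtrsim1$. The factor $\ell q^2/\delta$ is polynomial in $N$ and $\alpha$. So this contradicts \eqref{eq:upper}, if we first choose $C_0$ large and then $C$ large. \qed

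\section{Few sign rules suffice}\label{sec:rules}

This section proves Proposition~\ref{prop:rules}. We fix $e=\Delta^{O(1)}$, $B=\tau\Delta^{O(n)}$ and $\eta=\Delta^{-Cn}$, with large enough constants. Let $\mathcal Q$ be the finite set of pairs of nonzero integer polynomials of type $(e,B)$. We say that $\lambda$ \emph{respects} $(u,v)$ if $\lambda(u)\lambda(v)\lambda(uv)>0$.

We argue by contradiction. So we assume that every list of $\Delta^{O(n)}$ pairs from $\mathcal Q$ is respected by some $\lambda$ with $\lambda(1)>0$ and all $\lambda(H_j)>0$. After a perturbation, $\lambda$ vanishes on no nonzero integer polynomial of degree at most $2e$.

\subsection{Random signs}

\begin{lemma}\label{lem:random}
There is a probability distribution on such maps $\lambda$ under which each pair of $\mathcal Q$ is respected with probability at least $1-\eta$.
\end{lemma}
\begin{proof}
Put $N=\binom{2e+n}{n}$. Whether $\lambda$ respects a pair depends on the signs of three linear forms on $\RR^N$. On $q$ pairs this allows at most $(6q+1)^N$ patterns. So the sets of violated pairs form a family of VC-dimension $O(N\lg N)$.

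By \cite{HW}, every probability distribution $\pi$ on $\mathcal Q$ has an $\eta$-net of size $(N/\eta)^{O(1)}=\Delta^{O(n)}$. This is a list of pairs that meets every set of the family whose measure exceeds $\eta$. A map $\lambda$ that respects the net therefore violates a set of $\pi$-measure at most $\eta$. The minimax theorem finishes the proof.
\end{proof}

We adjoin a finite sequence $\eps$ of infinitesimals, each infinitely smaller than the earlier ones. Put $\Lambda=\ZZ[\eps^{\pm1}]$ and $\cO=\Lambda[x]$, and let $\FF$ be the fraction field of $\cO$. From now on, degree refers to $x$ only, and height refers to both $x$ and $\eps$.

For $0\ne p\in\cO$, let $p^*\in\ZZ[x]$ be the coefficient of the dominant monomial in $\eps$. Then $(pp')^*=p^*p'^*$, and $p^*$ inherits the type of $p$. Define the random sign $\sgn p$ as the sign of $\lambda(p^*)$. It has three properties.
\begin{itemize}
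\item A sum of positive elements is positive.
\item On $\Lambda$ it is the usual ordering, and $\sgn(cp)=\sgn c\,\sgn p$ for $0\ne c\in\Lambda$.
\item For each fixed pair $p,p'$ of type $(e,B)$, the rule $\sgn(pp')=\sgn p\,\sgn p'$ fails with probability at most $\eta$.
\end{itemize}

We need types in a finite product $\cA$ of finite field extensions of $\FF$. An element $z\in\cA$ has type $(e',b')$ if it is integral over $\cO$ and $|\phi(z)|\le2^{b'}\varrho^{e'}$ for every $\varrho\ge1$ and every ring homomorphism $\phi:\cA\to\CC$ with $|\phi(\eps_j)|=1$ and $|\phi(x_i)|\le\varrho$. On $\cO$ this agrees with the earlier definition, by the maximum principle and the density of algebraically independent points. Types behave as usual under sums and products, and idempotents have type $(0,0)$. The ring $\cO$ is integrally closed, so traces and norms of integral elements lie in $\cO$.

In this section, \emph{small} means of type $(\Delta^{O(1)},\tau\Delta^{O(n)})$. An algebra is small if it has dimension $\Delta^{O(1)}$ and a basis of small elements. Factors and tensor squares of small algebras are small, and so are traces and norms of small elements. For random variables, $X\approx X'$ means $\EE|X-X'|\le\Delta^{O(n)}\eta$. These implied constants do not depend on $e,B,\eta$, and we take $(e,B)$ to cover all small elements. No element constructed below depends on $\lambda$.

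\subsection{Signatures}

Let $\beta$ be a nondegenerate symmetric bilinear form over $\FF$, of dimension $r=\Delta^{O(1)}$. A basis $v$ is \emph{regular} if its leading Gram minors $M_0=1,M_1,\dots,M_r$ are nonzero elements of $\cO$. We then put $\sig v=\sum_j\sgn M_{j-1}\sgn M_j$. A \emph{generic} basis consists of integer combinations of a given basis that avoid finitely many nonzero polynomial conditions. Integers of size $r^{O(1)}$ will always suffice.

\begin{lemma}\label{lem:inertia}
Let $v$ be a regular basis whose Gram matrix has small entries.
\begin{enumerate}
\item[(a)] If $v'$ is another such basis and all $\beta(v_i,v'_j)$ are small, then $\sig v\approx\sig v'$.
\item[(b)] If $z_1,\dots,z_{r/2}$ is a basis of a totally isotropic subspace and all $\beta(v_i,z_j)$ are small, then $\sig v\approx0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take a generic basis $v''$, and compare both $v$ and $v'$ with it. Let $M_{i,j}$ be the Gram determinant of $v_1,\dots,v_i,v''_1,\dots,v''_j$. It is nonzero for $i+j\le r$, by genericity, and zero for $i+j>r$. The Desnanot--Jacobi identity reads
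\[
M_{i,j}M_{i+1,j+1}=M_{i+1,j}M_{i,j+1}-(\text{a minor})^2 .
\]
Except with probability $O(r^2\eta)$, the sign rule holds for all the products in these identities. Assume that it does.

Suppose that $i+j\le r-2$. If $M_{i+1,j}$ and $M_{i,j+1}$ have opposite signs, then so do $M_{i,j}$ and $M_{i+1,j+1}$. Hence the sum of the products of consecutive signs along a monotone lattice path depends only on its endpoints. If $i+j=r-1$, then $M_{i+1,j}$ and $M_{i,j+1}$ have the same sign. So the sum is the same for all paths from $(0,0)$ to the line $i+j=r$. The paths along the two axes give $\sig v=\sig v''$.

(b) The basis $v''_1,z_1,v''_2,z_2,\dots$ is regular, and $M_{2j}$ is $(-1)^j$ times a square. So, if the sign rule holds for these squares, the summands of its signature cancel in pairs. Now apply (a).
\end{proof}

For a small algebra $\cA$ and a small invertible $z\in\cA$, let $S_\cA(z)=\sig v$, where $v$ is a regular basis of small elements for the form $(p,p')\mapsto\Tr(zpp')$. Fraction-free Gram--Schmidt gives a small orthogonal basis. For such a basis, $\sig v\approx\sum\sgn\beta(v_i,v_i)$. So Lemma~\ref{lem:inertia} gives the following rules, for small invertible arguments.
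\begin{enumerate}
\item[(T1)] $S_\cA(zp^2)\approx S_\cA(z)$, and $S_\cA(cz)\approx\sgn(c)S_\cA(z)$ for $c\in\Lambda$.
\item[(T2)] $S_\cA(az)+S_\cA(a'z)\approx S_\cA((a+a')z)+S_\cA(aa'(a+a')z)$, by \eqref{eq:witt}.
\item[(T3)] $S_{\cA\times\cA'}(z,z')\approx S_\cA(z)+S_{\cA'}(z')$, and $S_{\cA\otimes\cA'}(z\otimes z')\approx S_\cA(z)S_{\cA'}(z')$.
\end{enumerate}

\subsection{Hermite's inequality}

Over an ordered field, the signature of the trace form counts real roots, and so it dominates every twisted signature. The next lemma recovers this for random signs.

\begin{lemma}\label{lem:hermite}
If $\cA$ is a small field and $0\ne b\in\cA$ is small, then $\EE|S_\cA(b)|\le\EE\,S_\cA(1)+\Delta^{O(n)}\eta$.
\end{lemma}
\begin{proof}
Let $\theta$ be a small primitive element, with monic minimal polynomial $p$ of degree $r$. Put $P_j=p^{(j)}(\theta)\ne0$ for $0<j<r$, and write $S=S_\cA$. We show that, for small nonzero $a,a'$ and a uniform subset $I\subseteq\{1,\dots,r-1\}$,
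\begin{equation}\label{eq:hermite}
\EE_I\,S(aP_I)\,S(a'P_I)\approx S(aa').
\end{equation}
The lemma then follows from the cases $(a,a')=(1,b),(1,1),(b,b)$. Indeed, $2|S(P_I)S(bP_I)|\le S(P_I)^2+S(bP_I)^2$ and $S(b^2)\approx S(1)$.

The algebra $\cA\otimes\cA$ is the product of the diagonal factor $\cA$ and of fields $L$ in which the two images $\theta,\theta'$ of $\theta$ differ. Put $u_j=P_j\otimes P_j$ and
\[
\Phi_L(z)=\EE_I\,S_L\bigl(z\,u_I\,(a\otimes a')\bigr).
\]
By (T1) and (T3), the left-hand side of \eqref{eq:hermite} is $\approx S(aa')+\sum_L\Phi_L(1)$. It remains to show that $\Phi_L(1)\approx0$.

We use an algebraic form of Thom's lemma, akin to the generalized Taylor formulas of \cite{War}. Put $q_j(c)=p^{(j)}(\theta+c(\theta'-\theta))\in L[c]$ and $Z_j=\int_0^1q_j$. Since $q_j'=(\theta'-\theta)q_{j+1}$,
\[
q_j(c)\,Z_{j+1}=q_j(0)\int_c^1q_{j+1}+q_j(1)\int_0^cq_{j+1}.
\]
Start from $q_r=r!$. Descending induction on $j$ gives
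\[
q_j(c)\,Z_{j+1}\cdots Z_r=\sum_{J\subseteq\{j,\dots,r-1\}}w_{j,J}(c)\prod_{i\in J}q_i(1)\prod_{j\le i<r,\ i\notin J}q_i(0),
\]
where each $w_{j,J}\in\QQ[c]$ is positive on $(0,1)$.

Integrate the case $j=1$ over $[0,1]$, and multiply by $\prod_{0<i<r}q_i(0)$. We have $Z_1=(p(\theta')-p(\theta))/(\theta'-\theta)=0$. Hence the small nonzero elements $u_J\prod_{i\notin J}q_i(0)^2$ of $L$ are positively dependent.

Represent such an element by the coefficients in $x$ of its traces against a small basis of $L$. This gives a vector over $\Lambda$ of length $\Delta^{O(n)}$. By Lemma~\ref{lem:prune}(a) there is a relation $a_0+\dots+a_q=0$ with $q\le\Delta^{O(n)}$ and no vanishing proper subsum. Each $a_j$ is small, and is the product of a positive element of $\Lambda$, some $u_J$, and a square.

By (T1), $\Phi_L$ is approximately odd and $\Phi_L(a_jz)\approx\Phi_L(z)$. It also inherits (T2). Products of $O(\lg q)$ subsums are small. So Lemma~\ref{lem:cancel}, with the norm $\EE|\cdot|$, gives $\Phi_L(1)\approx0$.
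\end{proof}

\subsection{Eliminating the variables}

Take unknowns $Y_1,\dots,Y_t$ of weight $w$ and $X_1,\dots,X_n$ of weight $1$. Take the infinitesimals in the order $\eps_1,\dots,\eps_t,\eps'_n,\eps''_n,\dots,\eps'_1,\eps''_1$. Put $\delta_k=2^{n-k}tw$, so that $\delta_k=tw+\sum_{i>k}\delta_i$. For $j\le t$ and $k=n,\dots,1$ define
\[
F_j=Y_j^2-H_j(X)+\eps_j,\qquad G_k=J_k+\eps'_kX_k^{\delta_k+1}+\eps''_k .
\]
Here $J_k$, for $0\le k\le n$, is the Jacobian determinant of $F_1,\dots,F_t,G_n,\dots,G_{k+1}$ with respect to $Y_1,\dots,Y_t,X_n,\dots,X_{k+1}$. By induction, $J_k$ has weighted degree at most $\delta_k$. So the leading forms of the $F_j$ and $G_k$ are $Y_j^2$ and $\eps_k'X_k^{\delta_k+1}$.

Substitute $X_i=x_i$ for $i\le k$, and let
\[
\cA_k=\FF[Y,X_{k+1},\dots,X_n]/(F_1,\dots,F_t,G_n,\dots,G_{k+1}).
\]
The equations form a Gr\"obner basis whose leading coefficients are units of $\cO$. So the unknowns are integral over $\cO$, and $\cA_k$ has a monomial basis with at most $\Delta$ elements.

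\paragraph{The algebra $\cA_k$ is small.} Let $2^b$ bound the $\ell^1$-norms of the equations. The logarithm of this bound at most doubles at each of the $n$ steps, up to an additive $O((n+t)\lg\Delta)$. So $b=\tau\Delta^{O(1)}$. Given $\phi$ and $\varrho$ as in the definition of types, let $M$ be the maximum of $\varrho$, the $|\phi(X_i)|$ and the $|\phi(Y_j)|^{1/w}$. If $M>\varrho$, the equation of an unknown that attains the maximum gives $M\le2^b$. Thus $M\le2^b\varrho$, and the unknowns are small.

\paragraph{The algebra $\cA_k$ is a field.} Each equation has a constant term $\eps_j$ or $\eps_i''$ that occurs nowhere else. So the same quotient taken over $\QQ[\eps,x]$ is a polynomial ring, and $\cA_k$ is a localization of it. Being a domain of finite dimension over $\FF$, it is a field. By the Jacobian criterion, $J_k\ne0$ in $\cA_k$.

\begin{lemma}\label{lem:sweep}
For $1\le k\le n$ we have $S_{\cA_k}(1)\approx-S_{\cA_{k-1}}\bigl((X_k-x_k)J_{k-1}\bigr)$.
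\end{lemma}
\begin{proof}
Keep $X_k$ as an unknown, and consider the algebra $\mathcal C$ defined by the equations
\[
F_1,\dots,F_t,\ G_n,\dots,G_{k+1},\ (X_k-x_k)\,G_k .
\]
We have $G_k\ne0$ in $\cA_k$, because $\eps_k''$ does not occur in the equations of $\cA_k$ or elsewhere in $G_k$. Hence $\mathcal C=\cA_k\times\cA_{k-1}$. The Jacobian determinant of these equations is the invertible element $\mathcal J=(G_kJ_k,\ (X_k-x_k)J_{k-1})$.

We use the weighted Euler--Jacobi theorem \cite[Cor.~1.18]{CDS}. It concerns a square system with simple zeros whose weighted leading forms vanish simultaneously only at the origin. It states that $\Tr(f/\mathcal J)=0$ whenever the weighted degree of $f$ is less than the sum of the degrees of the equations minus the sum of the weights. Here this threshold is $2\delta_k+1$.

The weighted degrees of the basis monomials of $\mathcal C$ are distributed symmetrically in $[0,2\delta_k+1]$. So exactly half of these monomials $f$ have degree at most $\delta_k$. The corresponding elements $f\cdot\operatorname{Norm}(\mathcal J)/\mathcal J$ are small. They span a totally isotropic subspace for the form $\Tr(\mathcal Jpp')$. By Lemma~\ref{lem:inertia}(b) and (T3),
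\[
S_{\cA_k}(G_kJ_k)+S_{\cA_{k-1}}\bigl((X_k-x_k)J_{k-1}\bigr)\approx0 .
\]

Finally, $\eps_k'$ and $\eps_k''$ are smaller than all the infinitesimals that occur in $\cA_k$ and $J_k$. Take a generic basis of $\cA_k$. The Gram minors for $G_kJ_k$ are polynomials in $\eps_k',\eps_k''$, and their constant terms are the nonzero Gram minors for $J_k^2$. So they have the same signs, and $S_{\cA_k}(G_kJ_k)\approx S_{\cA_k}(J_k^2)\approx S_{\cA_k}(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rules}]
Lemmas~\ref{lem:hermite} and~\ref{lem:sweep}, applied for $k=n,\dots,1$, give
\[
\EE\,S_{\cA_n}(1)\le\EE\,S_{\cA_0}(1)+\Delta^{O(n)}\eta .
\]
The basis $(Y_I)$ of $\cA_n$ is orthogonal, and $\Tr(Y_I^2)=2^t\prod_{j\in I}(H_j-\eps_j)$. Since $\lambda(H_j)>0$, we get $S_{\cA_n}(1)\approx2^t$.

The algebra $\cA_0$ is defined over the ordered field $\QQ(\eps)$, on which $\sgn$ is not random. By Hermite's theorem \cite[Ch.~4]{BPR06}, the signature of its trace form is the number of solutions of its equations in the real closure of $\QQ(\eps)$. A solution would have $H_j(X)=Y_j^2+\eps_j>0$ for all $j$. By infeasibility and Tarski's transfer principle there is none. So $S_{\cA_0}(1)\approx0$.

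We conclude that $2^t\le\Delta^{O(n)}\eta$. This is false for $\eta=\Delta^{-Cn}$ with $C$ large.
\end{proof}

\section{Conclusion}

Nonnegativity of an integer polynomial, and infeasibility of a system of polynomial inequalities, have exact rational certificates that can be found in singly exponential time. For a fixed number of variables the time is polynomial.

We have not optimized the exponents, and we have not implemented the algorithm. For $n=1$ the algorithm of \cite{BDT} is much faster. It remains open whether certificates can be found in time $\tau^{O(1)}d^{O(n)}$, which is the cost of deciding nonnegativity. Our number of squares also grows with $d$, and we do not know how to avoid this within the same running time.

\appendix
\section{Auxiliary lemmas}

\subsection{Pruning a positive combination}

\begin{lemma}\label{lem:prune}
Consider nonzero vectors of length $N$ over $\ZZ$, or over the ordered ring $\Lambda$, with entries of height at most $b$.
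\begin{enumerate}
\item[(a)] If they are positively dependent, then at most $N+1$ of them satisfy a relation with no vanishing proper subsum. Its coefficients are positive elements of the ring, of height at most $N(b+\lg N)$.
\item[(b)] Over $\ZZ$, a given nonnegative rational combination of them can be rewritten in polynomial time as a nonnegative combination of linearly independent ones. The new weights are given by Cramer's rule.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take a positive relation of minimal support over the fraction field. The relations on this support form a line, since otherwise we could move along a second relation until a coefficient vanishes. So no proper subsum vanishes, and Cramer's rule gives the coefficients as minors. Part (b) is the usual passage to a basic solution of a linear program.
\end{proof}

\subsection{Cancellation}

The following is a quantitative form of the fact that a signature admitting a vanishing sum of positive elements is zero.

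\begin{lemma}\label{lem:cancel}
Let $a_0+\dots+a_q=0$ in a domain, where $q\ge1$ and no proper nonempty subsum vanishes. Put $k=\lceil\lg q\rceil$. Let $\Phi$ take values in a normed space. Assume that each of
\[
\Phi(-a_0)+\Phi(a_0),\qquad\Phi(a_jz)-\Phi(z),\qquad\Phi(az)+\Phi(a'z)-\Phi(sz)-\Phi(aa'sz)
\]
has norm at most $\gamma$. Here $z$ is any product of at most $2k$ proper subsums, and $a,a',s=a+a'$ are proper subsums. Then $\|\Phi(1)\|\le(q+1)\gamma$.
\end{lemma}
\begin{proof}
We prove the following by induction on $i\le k$. If $s$ is a proper subsum with $l\le2^i$ summands, and $z$ is a product of at most $2(k-i)$ proper subsums, then $\|\Phi(sz)-\Phi(z)\|\le(2l-1)\gamma$.

The case $l=1$ is a hypothesis. Otherwise write $s=a+a'$, where each part has at most $2^{i-1}$ summands. Let $\gamma_1,\gamma_2$ be the inductive bounds for $a,a'$. Then
\begin{align*}
2\Phi(sz)-2\Phi(z)={}&\bigl[\Phi(sz)+\Phi(aa'sz)-\Phi(az)-\Phi(a'z)\bigr]+\bigl[\Phi(sz)-\Phi(aa'sz)\bigr]\\
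&+\bigl[\Phi(az)-\Phi(z)\bigr]+\bigl[\Phi(a'z)-\Phi(z)\bigr].
\end{align*}
The first bracket has norm at most $\gamma$. The second has norm at most $\gamma_1+\gamma_2$, by the induction hypothesis at $sz$ and at $a'sz$. The last two have norms at most $\gamma_1$ and $\gamma_2$. So the error for $s$ is at most $\gamma_1+\gamma_2+\gamma/2\le(2l-1)\gamma$.

Finally, take $s=a_1+\dots+a_q=-a_0$ and $z=1$. Then $\Phi(-a_0)$ is within $(2q-1)\gamma$ of $\Phi(1)$, and within $2\gamma$ of $-\Phi(1)$.
\end{proof}

\subsection{An integral version of Forster's position}

Forster \cite{For} showed that vectors in general position can be made isotropic by a linear map followed by normalization. We need an approximate version with bounded integers and no assumption of general position.

\begin{lemma}\label{lem:forster}
Let $(g_I)$ be a finite family of nonzero integer polynomials of type $(E,B)$, with $B\ge1$, and put $N=\binom{E+n}{n}$. There are integers $1\le r\le N$ and $Q\ge1$, polynomials $e_1,\dots,e_r\in\ZZ[x]$, a probability distribution $\mu$ on the indices, and vectors $v_I\in\ZZ^r$ for $I$ in the support of $\mu$, such that:
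\begin{enumerate}
\item[(i)] $\mu$ is at most $N$ times the uniform distribution;
\item[(ii)] $\sum_av_{I,a}e_a$ is a positive integer multiple of $g_I$;
\item[(iii)] $\|v_I\|\le Q$ and $\EE_\mu\,v_Iv_I^\top\succeq\frac{Q^2}{256r}\,\mathrm{Id}$;
\item[(iv)] $Q$ and the $e_a$ have type $(E,BN^{O(1)})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be a nonzero subspace of minimal dimension $r$ that contains at least a fraction $r/N$ of the family. For every proper subspace $W'$ of $W$, the set $W\setminus W'$ contains at least a fraction $1/N$ of the family. Draw a basis of $W$ from the family, choosing each vector uniformly among those in $W$ outside the span of the earlier ones. Let $\mu$ be the distribution of a uniformly chosen member of this basis. Then (i) holds.

Choose $r$ monomials whose coefficients are coordinates on $W$, and let $\bar g_I\in\ZZ^r$ be the coordinate vector of $g_I$. For a nonsingular integer matrix $T$, put
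\[
\Psi(T)=\EE_\mu\ln\|T\bar g_I\|^2-\tfrac2r\ln|\det T| .
\]
Hadamard's inequality, applied to the random basis, gives $\Psi\ge0$. Also $\Psi(\mathrm{Id})\le2B$.

Let $C_T=\EE_\mu\,\xi_I\xi_I^\top$, where $\xi_I=T\bar g_I/\|T\bar g_I\|$. Suppose that $C_T$ has an eigenvalue below $1/(64r)$. Round $8r$ times a unit eigenvector to an integer vector $z$. Then $z^\top C_Tz\le\|z\|^2/(25r)$. Replace $T$ by $(\|z\|^2\mathrm{Id}+zz^\top)T$. Up to a scalar, this stretches the direction $z$ by $2$. So it changes $\Psi$ by at most $3/(25r)-2\ln2/r<-1/r$.

Starting from the identity, we reach $C_T\succeq\mathrm{Id}/(64r)$ after at most $2Br$ steps. The entries of $T$ then have bitsize $BN^{O(1)}$. Put $Q=\lceil\max\|T\bar g_I\|\rceil$. Let $v_I$ be a positive integer multiple of $T\bar g_I$ with norm in $[Q/2,Q]$. This gives (iii).

Finally, Cramer's rule gives a positive integer $c$ and integer polynomials $e_a\in W$, all of height $BN^{O(1)}$, such that $T\bar e_a$ is $c$ times the $a$-th unit vector. This gives (ii) and (iv).
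\end{proof}

\end{document}
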